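\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemm}[thrm]{Lemma}
\newtheorem{propo}[thrm]{Proposition}
\newtheorem{coro}[thrm]{Corollary}
\newtheorem{defi}[thrm]{Definition}
\newtheorem{question}{Question}

\newcommand{\bF}{\mathbb F}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bE}{\mathbb E}
\DeclareMathOperator{\bd}{bd}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Shadows, minors and crossing simplices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The shadow $\partial H$ of an $r$-uniform hypergraph $H$ consists of the $(r-1)$-sets that lie in its edges. Wagner introduced homological minors of hypergraphs and conjectured that, as in Mader's theorem for graphs, a large ratio $|H|/|\partial H|$ forces a large complete minor. We prove this conjecture: over any field, the complete $r$-uniform hypergraph on $t$ vertices is a homological minor of $H$ whenever
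\[ |H| > (4t)^{r(r+3)/2}\,|\partial H|. \]
It follows that among the $d$-simplices spanned by $n$ points in $\bR^d$, any $Cn^d$ include $q$ vertex-disjoint ones with a common point, where $C=C(d,q)$. This is the bound conjectured by Dey and Pach. We deduce that the second selection lemma holds with exponent $d+1$ up to a logarithmic factor, and that $n$ points in $\bR^d$ have at most $n^{d-1/d+o(1)}$ halving hyperplanes.
\end{abstract}

\section{Introduction}

We identify an $r$-uniform hypergraph, or {\em $r$-graph}, with its set of edges, and write $K_t^r$ for the complete $r$-graph on $[t]$. A {\em face} of an $r$-graph $H$ is a subset of an edge. The faces form a simplicial complex $\langle H\rangle$, and those of size $r-1$ form the {\em shadow} $\partial H$. Fix a field $\bF$. Let $C_s(H)$ be the space of $\bF$-linear combinations of oriented faces of size $s$, and let $\bd : C_s(H)\to C_{s-1}(H)$ be the usual boundary map. The empty face is denoted by $1$, and it is the boundary of every vertex. For a chain $c$, let $V(c)$ be the union of the faces that appear in $c$.

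\begin{defi}\label{minor}
A {\em $K_t^r$-minor} in $H$ consists of disjoint sets $V_1,\dots,V_t\subset V(H)$ and linear maps $\phi : C_s(K_t^r)\to C_s(H)$, for $0\le s\le r$, such that
\[ \phi(1)=1,\qquad \bd\phi=\phi\bd,\qquad V(\phi(S))\subset\bigcup_{i\in S}V_i \quad\mbox{for every face } S \mbox{ of } K_t^r. \]
\end{defi}

An ordinary $K_t$-minor in a graph gives an example: $\phi(i)$ is a vertex of the $i$th branch set, and $\phi(ij)$ is a path inside two branch sets. Over $\bF_2$, a $K_t^r$-minor is in particular a {\em homological minor} in the sense of Wagner~\cite{W1,W2}, whose definition asks only that disjoint faces be sent to vertex-disjoint chains. Such maps are also studied in~\cite{GPPTW}.

\medskip

Mader~\cite{Mader} showed that a graph of sufficiently large average degree contains a subdivision of $K_t$. The same statement is false for triple systems, since Brown, Erd\H{o}s and S\'os~\cite{BES} constructed triple systems with $\Omega(n^{5/2})$ edges and no triangulated sphere. Wagner conjectured that it becomes true in every dimension when subdivisions are replaced by homological minors: an $r$-graph with $|H|>C(r,t)|\partial H|$ should have $K_t^r$ as a homological minor. He proved the corresponding statement for random complexes, using their expansion~\cite{W1}. For arbitrary $r$-graphs, the earlier bounds known to us come from finding a subdivision~\cite{KLNS,LNY,Sankar}. They require order $n^{8/3}$ edges when $r=3$, and order $n^{r-\epsilon}$ edges, with $\epsilon=\epsilon(r)$ small, in general. Our main result proves Wagner's conjecture.

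\begin{thrm}\label{main}
Let $t\ge r\ge 1$. Over any field, every $r$-graph $H$ with
\[ |H|>(4t)^{r(r+3)/2}\,|\partial H| \]
contains a $K_t^r$-minor.
\end{thrm}

Thus $O(n^{r-1})$ edges are enough. This order of magnitude is best possible, by the following simple proposition.

\begin{propo}\label{lower}
For fixed $t>r\ge2$ there are $n$-vertex $r$-graphs with $(t-r-o(1))\binom{n}{r-1}$ edges and no $K_t^r$-minor.
\end{propo}

For graphs, average degree of order $t\sqrt{\log t}$ forces a $K_t$-minor~\cite{Kos,Tho}. This suggests the following question.

\begin{question}\label{linear}
For fixed $r$, can the constant in Theorem~\ref{main} be replaced by $t^{1+o(1)}$?
\end{question}

The proof of Theorem~\ref{main} resembles the shadow method used by Kostochka, Mubayi and Verstra\"ete~\cite{KMV} for expansions of graphs. They discard $O(|\partial H|)$ edges so that every set in the shadow has large codegree. A graph found in the link of a vertex can then be completed by giving each of its edges a new vertex of its own. We find a $K_t^{r-1}$-minor in the link of a vertex, and complete it by filling each of its cycles from a reservoir of new vertices. In place of $O(|\partial H|)$ discarded edges we have $O(|\partial H|)$ linear conditions, and these are passed down to the link.

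\subsection{Embeddings and crossing simplices}

A complete minor carries the obstructions behind the van Kampen--Flores theorem and the colored Tverberg theorem of \v{Z}ivaljevi\'c and Vre\'cica~\cite{ZV}. We obtain a version of both for sparse hypergraphs.

\begin{thrm}\label{tverberg}
Let $q$ be a prime, and let $d\ge1$ and $r$ satisfy $q(r-1)\ge(q-1)d$. If $H$ is an $r$-graph with
\[ |H|>(8qr)^{r(r+3)/2}\,|\partial H|, \]
then for every continuous map $f:\langle H\rangle\to\bR^d$ there are $q$ pairwise disjoint edges whose images have a common point.
\end{thrm}

Write $f_k$ for the number of $k$-dimensional faces of a complex. The case $q=2$, $d=2k$, $r=k+1$ of Theorem~\ref{tverberg} gives the following.

\begin{coro}\label{grunbaum}
If a finite simplicial complex has a continuous embedding in $\bR^{2k}$, then $f_k\le C_kf_{k-1}$, where $C_k$ depends only on $k$.
\end{coro}

A linear bound of this kind was conjectured by Gr\"unbaum~\cite{Gru}. Adiprasito~\cite{Adi} proved $f_k\le(k+2)f_{k-1}$ for piecewise linear embeddings by Lefschetz theory, and for $k\ge3$ this covers continuous embeddings as well~\cite{Bry}. So the new case of Corollary~\ref{grunbaum} is $k=2$, where the best bound we know for continuous embeddings is $f_2=O(f_0^{8/3})$, a consequence of~\cite{Sankar}.

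\medskip

Now let $P$ be a set of $n$ points in $\bR^d$ in general position, meaning that no $d+1$ of them lie on a hyperplane. We view the edges of a $(d+1)$-graph on $P$ as closed simplices. Dey and Pach~\cite{DP} conjectured that forbidding $q$ vertex-disjoint simplices with a common point leaves only $O(n^d)$ edges. This was known for $q=2$~\cite{DP}, and for $d=2$, $q=3$ by a result of Suk~\cite{Suk}. Theorem~\ref{tverberg}, applied with $r=d+1$ and any prime at least $q$, gives all cases.

\begin{coro}\label{deypach}
Fix $d\ge1$ and $q\ge2$. If a $(d+1)$-graph on $P$ has no $q$ vertex-disjoint edges with a common point, then it has $O(n^d)$ edges.
\end{coro}

The edges through one vertex show that the order is right. The conjecture is also stated with a common {\em interior} point, and Corollary~\ref{deypach} gives that version when the coordinates of $P$ are algebraically independent. Indeed, if vertex-disjoint simplices have a common point but no common interior point, then shrinking each one slightly empties their intersection. Their vertices therefore lie on the boundary of a semialgebraic set defined over $\mathbb Q$.

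\subsection{Point selection and halving hyperplanes}

The second selection lemma states that any $\beta n^{d+1}$ simplices spanned by $P$ include $\Omega(\beta^{s}n^{d+1})$ with a common point, for some $s=s(d)$. It was proved in the plane by B\'ar\'any, F\"uredi and Lov\'asz~\cite{BFL}, and in general by Alon, B\'ar\'any, F\"uredi and Kleitman~\cite{ABFK} together with~\cite{ZV}, with $s=(4d+1)^{d+1}$. Rubin~\cite{Rubin} lowered the exponent to the polynomial $(d^4+d)(d+1)+\epsilon$. In the plane the exponent $3$ is known up to a logarithmic factor~\cite{ACEGSW,NS}. We extend the planar bound to every dimension.

\begin{thrm}\label{selection}
Fix $d\ge1$ and let $a=(d+1)^2(d+4)/2$. If $H$ is a nonempty $(d+1)$-graph on $P$ with $\beta n^{d+1}$ edges, then some point of $\bR^d$ lies in
\[ \Omega\left(\frac{\beta^{d+1}n^{d+1}}{(\log(1/\beta))^{a}}\right) \]
edges of $H$. The implicit constant depends only on $d$.
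\end{thrm}

A {\em halving hyperplane} of $P$ is spanned by $d$ points of $P$ and has $(n-d)/2$ points of $P$ on each side.

\begin{thrm}\label{halving}
For fixed $d\ge2$, the number of halving hyperplanes of $P$ is
\[ O\left(n^{d-1/d}(\log n)^{d(d+3)/2}\right). \]
\end{thrm}

Stronger bounds are known for $d=2$ and $d=3$~\cite{Dey,SST}. For $d\ge4$, Theorem~\ref{halving} improves the best bounds known to us. These are $O(n^{4-1/18})$ for $d=4$, due to Sharir~\cite{Sharir}, and for $d\ge5$ the bounds that follow from the selection lemma, as in~\cite{Rubin}.

\section{Preliminaries}

{\bf Notation and terminology.} We regard chains as elements of the exterior algebra generated by the vertices. After ordering the vertices, the face $\{v_1<\dots<v_s\}$ is $v_1\wedge\dots\wedge v_s$. A chain $z$ is a {\em cycle} if $\bd z=0$. For a vertex $u$ we have
\begin{equation}\label{cone}
\bd(u\wedge z)=z-u\wedge\bd z.
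\end{equation}
For a set $X$ of vertices, $H[X]$ is the set of edges contained in $X$, and $d_H(u)$ is the number of edges containing the vertex $u$. The only nonempty $0$-graph is $\{\emptyset\}$, and its shadow is empty. A {\em $p$-random} subset contains each element independently with probability $p$. Logarithms are to base $2$.

\medskip

As in~\cite{KMV}, we call $H$ {\em $k$-full} when each member of $\partial H$ lies in at least $k$ edges. The next lemma is taken from that paper.

\begin{lemm}[\cite{KMV}]\label{full}
For $k\ge1$, every $r$-graph $H$ has a $(k+1)$-full subgraph $F$ with $|F|\ge|H|-k|\partial H|$.
\end{lemm}

\begin{proof}
While some $(r-1)$-set lies in at least one and at most $k$ of the remaining edges, remove those edges. No member of $\partial H$ is used twice.
\end{proof}

Our main tool is a linear counterpart of Lemma~\ref{full}. It finds a small set of edges from which every edge $e$ can be rebuilt, using only the vertices of $e$ and of a random reservoir $U$. For $r=1$ it is a form of the sampling lemma of Karger, Klein and Tarjan~\cite{KKT}. Random reservoirs were used for building surfaces by Kupavskii, Polyanskii, Tomon and Zakharov~\cite{KPTZ}.

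\begin{lemm}\label{basis}
Let $H$ be an $r$-graph, and let $\mu$ be a linear map on $C_r(H)$ of rank at most $N$. To each $U\subset V(H)$ one can assign a subgraph $B\subset H$ and a linear map $R:C_r(H)\to C_r(B)$ so that

{\rm(i)} $\mu(R(c))=\mu(c)$ and $V(R(c))\subset U\cup V(c)$ for all $c\in C_r(H)$;

{\rm(ii)} if $U$ is $p$-random, where $0<p<1$, then $\bE|B|\le p^{-r}N$.
\end{lemm}

\begin{proof}
For $G\subset H$, let $\rk G$ be the dimension of the span of $\{\mu(e):e\in G\}$. For $Y\subset X\subset V(H)$ put
\[ \delta(X,Y)=\rk H[X]-\rk\{e\in H[X]:Y\not\subset e\}. \]

Fix $U$, and let $Y\subset V(H)\setminus U$. An edge $e$ of $H[U\cup Y]$ satisfies $e\setminus U=Y$ if it contains $Y$, and $e\setminus U\subsetneq Y$ otherwise. Choose a set $B_Y$ of $\delta(U\cup Y,Y)$ edges of the first kind whose images under $\mu$, together with the images of all edges of the second kind, span $\mu(C_r(H[U\cup Y]))$. Let $B$ be the union of the sets $B_Y$. By induction on $|Y|$, the space $\mu(C_r(H[U\cup Y]))$ is spanned by the images of the edges of $B[U\cup Y]$. Taking $Y=e\setminus U$, we find for each $e\in H$ a combination $R(e)$ of edges of $B[U\cup e]$ with $\mu(R(e))=\mu(e)$. Extending $R$ linearly gives (i).

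For (ii), let $x=(1-p)/p$. If $Y\subset X$, then $\Pr(U=X\setminus Y)=x^{|Y|}\Pr(U=X)$. Substituting $X=U\cup Y$, we get
\[ \bE|B|=\sum_{X\subset V(H)}\Pr(U=X)\sum_{Y\subset X}x^{|Y|}\delta(X,Y). \]
For each $X$, choose $E\subset H[X]$ with $|E|=\rk E=\rk H[X]\le N$. The edges of $E$ that do not contain $Y$ have independent images, so $\delta(X,Y)$ is at most the number of edges of $E$ that contain $Y$. Hence the inner sum is at most
\[ \sum_{e\in E}\sum_{Y\subset e}x^{|Y|}=|E|(1+x)^r\le p^{-r}N. \qedhere \]
\end{proof}

\section{Proof of Proposition \ref{lower}}

Consider any $K_t^r$-minor, and let $\chi$ be the homomorphism of exterior algebras that sends each vertex of $V_i$ to $i$. It commutes with $\bd$. We claim that $\chi(\phi(S))=S$ for every face $S$ of $K_t^r$. This holds for the empty face. For nonempty $S$, the chain $\chi(\phi(S))$ has degree $|S|$ and involves only the elements of $S$, so it is a multiple of $S$. By induction its boundary is $\bd S\ne0$, and the claim follows. In particular, for every $r$-set $S\subset[t]$ we have $\phi(S)\neq0$, so $\bigcup_{i\in S}V_i$ contains an edge.

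Now let $H$ consist of all $r$-subsets of $[n]$ that meet a fixed set $Z$ of size $t-r$. Then $|H|=(t-r-o(1))\binom n{r-1}$. Among any $t$ disjoint sets, some $r$ avoid $Z$, and their union contains no edge. So $H$ has no $K_t^r$-minor. \qed

\section{Proof of Theorem \ref{main}}

We prove a stronger statement, in which the minor must also satisfy a given system of linear conditions. Fix $t\ge1$ and put $c_r=(4t)^{r(r+3)/2}$, so that $c_0=1$ and $c_r=(4t)^{r+1}c_{r-1}$. Theorem~\ref{main} is the case $m=0$ of the following.

\begin{thrm}\label{labelled}
Let $0\le r\le t$, let $H$ be an $r$-graph, and let $\lambda:C_r(H)\to\bF^m$ be linear. If
\[ |H|>c_r(|\partial H|+m), \]
then $H$ has a $K_t^r$-minor $\phi$ such that $\lambda(\phi(\bd T))=0$ for every $(r+1)$-set $T\subset[t]$.
\end{thrm}

\begin{proof}
We use induction on $r$. If $r=0$, the hypothesis forces $H=\{\emptyset\}$ and $m=0$. We take $\phi(1)=1$ and all $V_i$ empty.

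Let $r\ge1$ and $N=|\partial H|+m$. The map
\[ \mu=(\bd,\lambda):C_r(H)\to C_{r-1}(H)\oplus\bF^m \]
has rank at most $N$. Partition $V(H)$ into sets $A,U_1,\dots,U_t$ by placing each vertex independently in $A$ with probability $1/2$, and in each $U_i$ with probability $1/(2t)$. Let $B_i$ and $R_i$ be given by Lemma~\ref{basis} for $\mu$ and $U_i$. For $u\in A$ define
\[ L_u=\{e\setminus\{u\}:u\in e\in H[A]\}\qquad\mbox{and}\qquad m_u=\sum_{i=1}^td_{B_i}(u). \]
We regard $L_u$ as an $(r-1)$-graph with vertex set $A\setminus\{u\}$.

First we choose $u$. Adding $u$ to a member of $\partial L_u$ gives a member of $\partial H$, so $\sum_{u\in A}|\partial L_u|\le r|\partial H|\le rN$. Also
\[ \bE\sum_{u\in A}|L_u|=r2^{-r}|H|\qquad\mbox{and}\qquad\bE\sum_{u\in A}m_u\le r\sum_{i=1}^t\bE|B_i|\le rt(2t)^rN. \]
Since $2^r(1+t(2t)^r)\le(4t)^{r+1}$ and $|H|>c_rN$, it follows that
\[ \bE\sum_{u\in A}\Big(|L_u|-c_{r-1}(|\partial L_u|+m_u)\Big)\ge r2^{-r}\big(|H|-c_rN\big)>0. \]
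So we may fix a partition and a vertex $u\in A$ with $|L_u|>c_{r-1}(|\partial L_u|+m_u)$.

Next we pass to the link. For a chain $c$, let $\pi(c)$ be the sum of its terms that contain $u$. If $z\in C_{r-1}(L_u)$ then $u\wedge z\in C_r(H)$, and we define
\[ \lambda'(z)=\big(\pi(R_1(u\wedge z)),\dots,\pi(R_t(u\wedge z))\big). \]
The $i$th entry lies in the span of the edges of $B_i$ through $u$. Thus $\lambda'$ is a linear map into a space of dimension $m_u$. By induction, $L_u$ has a $K_t^{r-1}$-minor $\phi'$, with sets $V_1',\dots,V_t'\subset A\setminus\{u\}$, such that for every $r$-set $S\subset[t]$ the chain
\[ z_S=\phi'(\bd S) \]
satisfies $\lambda'(z_S)=0$. Note that $z_S$ is a cycle and $V(z_S)\subset\bigcup_{j\in S}V_j'$.

Finally we extend $\phi'$. The sets $V_i=V_i'\cup U_i$ are disjoint. Let $\phi$ agree with $\phi'$ on faces of size less than $r$, and for an $r$-set $S$ with least element $i$ put
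\[ \phi(S)=R_i(u\wedge z_S). \]
By Lemma~\ref{basis}(i), $V(\phi(S))\subset U_i\cup\{u\}\cup V(z_S)$. Since $\lambda'(z_S)=0$, no term of $\phi(S)$ contains $u$. Therefore $V(\phi(S))\subset\bigcup_{j\in S}V_j$. As $R_i$ preserves both components of $\mu$, we obtain from \eqref{cone} that
\[ \bd\phi(S)=\bd(u\wedge z_S)=z_S=\phi(\bd S)\qquad\mbox{and}\qquad\lambda(\phi(S))=\lambda\big(u\wedge\phi'(\bd S)\big). \]
The first identity shows that $\phi$ is a $K_t^r$-minor. The second extends by linearity to all of $C_r(K_t^r)$, so for every $(r+1)$-set $T$,
\[ \lambda(\phi(\bd T))=\lambda\big(u\wedge\phi'(\bd\bd T)\big)=0. \qedhere \]
\end{proof}

\section{Proof of Theorem \ref{tverberg}}

We carry out the argument of \v{Z}ivaljevi\'c and Vre\'cica~\cite{ZV} at the level of chains, as Wagner~\cite{W1} did for random complexes. See~\cite{Mat2} for background. In this section $\bF=\bF_q$, and $g$ is the generator $1$ of $\bZ_q$, written multiplicatively when it acts.

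For a simplicial complex $X$, the {\em deleted join} $X^*$ has vertex set $V(X)\times\bZ_q$. Its faces are the sets $\bigcup_i\sigma_i\times\{i\}$, where the $\sigma_i$ are pairwise disjoint, possibly empty, faces of $X$. The group $\bZ_q$ acts by shifting the second coordinate. As $q$ is prime, it permutes the nonempty faces freely. We need two known results. The first concerns the chessboard complex.

\begin{thrm}[\cite{BLVZ}]\label{chess}
If $X$ consists of $2q-1$ isolated vertices, then the $(q-1)$-dimensional complex $X^*$ is $(q-2)$-connected.
\end{thrm}

The second is equivariant cellular approximation~\cite[Chapter II]{tD}: for a finite group $G$, every equivariant map between $G$-CW complexes is equivariantly homotopic to a cellular one.

\begin{lemm}\label{faces}
Let $q,d,r$ be as in Theorem~\ref{tverberg}, and let $t=(2q-1)r$. If an $r$-graph $F$ has a $K_t^r$-minor over $\bF_q$, then for every continuous $f:\langle F\rangle\to\bR^d$ there are $q$ pairwise disjoint faces of $F$ whose images have a common point.
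\end{lemm}

\begin{proof}
Suppose not. Let $X=\langle F\rangle$ and $N=(d+1)(q-1)$. The hypothesis $q(r-1)\ge(q-1)d$ says that $N\le qr-1$.

A point of $X^*$ is a formal convex combination $\sum_i\alpha_ix_i$ of points $x_i$ from pairwise disjoint faces. Send it to $(\alpha_i,\alpha_if(x_i))_{i\in\bZ_q}\in(\bR^{d+1})^q$. This map is continuous and equivariant. It misses the diagonal, since a point of the diagonal has all $\alpha_i=1/q$ and all $f(x_i)$ equal. Projecting and normalizing, we get an equivariant map from $X^*$ to the unit sphere of the orthogonal complement of the diagonal. This sphere is equivariantly homeomorphic to the join $\Sigma$ of $d+1$ copies of the boundary of the simplex on $\bZ_q$. Every face of $\Sigma$ has at most $N$ vertices, and $\bZ_q$ permutes the nonempty faces freely. Cellular approximation now gives an equivariant chain map from $X^*$ to $\Sigma$ that sends $1$ to $1$.

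Let $K\subset\langle K_t^r\rangle$ be the join of $r$ disjoint sets of $2q-1$ isolated vertices. Then $K^*$ is the join of $r$ copies of the complex in Theorem~\ref{chess}. By the K\"unneth formula its reduced homology vanishes below dimension $qr-1$. In other words, every cycle in $C_s(K^*)$ with $s\le qr-1$ is a boundary.

Let $\phi$ be the minor, and write $c^{(i)}$ for the copy of a chain $c$ on the vertices with second coordinate $i$. Define a linear map on the chains of $K^*$ by
\[ S_1^{(1)}\wedge\dots\wedge S_q^{(q)}\ \mapsto\ \phi(S_1)^{(1)}\wedge\dots\wedge\phi(S_q)^{(q)}. \]
The $S_i$ are pairwise disjoint, so the sets $V(\phi(S_i))$ are too, and the right side is a chain of $X^*$. The map commutes with $\bd$ by the Leibniz rule. It commutes with $g$ because the signs involved depend only on the sizes of the $S_i$. Composing, we obtain an equivariant chain map $\psi$ from $K^*$ to $\Sigma$ with $\psi(1)=1$.

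It remains to rule out $\psi$, which is the homological form of Dold's theorem~\cite{Dold}. Put $\theta_s=g-1$ for odd $s$, and $\theta_s=1+g+\dots+g^{q-1}$ for even $s$. Then $\theta_s\theta_{s-1}=0$, and $\ker\theta_s=\im\theta_{s-1}$ on every free $\bF_q[\bZ_q]$-module. Let $a_1$ be a vertex of $K^*$. For $s=1,\dots,N$ in turn, the chain $\theta_sa_s$ is a cycle, so we may choose $a_{s+1}\in C_{s+1}(K^*)$ with $\bd a_{s+1}=\theta_sa_s$. Let $b_s=\psi(a_s)$.

We claim that $b_s\in\im\theta_{s-1}+\im\bd$ for $s=N+1,N,\dots,1$. This is true for $s=N+1$, since $C_{N+1}(\Sigma)=0$. If $s\ge1$ and $b_{s+1}=\theta_sc+\bd c'$, then
\[ \theta_sb_s=\bd b_{s+1}=\theta_s\bd c. \]
The module $C_s(\Sigma)$ is free, so $b_s-\bd c\in\im\theta_{s-1}$, proving the claim. In particular $b_1=\theta_0c+\bd c'$ for some $c,c'$. The group acts trivially on the empty face, so $\bd b_1=q\bd c=0$. But $\bd b_1=\psi(\bd a_1)=1$, a contradiction.
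\end{proof}

{\bf Proof of Theorem \ref{tverberg}.} Let $t=(2q-1)r$ and $k=(q-1)r$. We have $(8qr)^{r(r+3)/2}\ge(4t)^{r(r+3)/2}+k$. By Lemma~\ref{full}, $H$ has a $(k+1)$-full subgraph $F$ with $|F|>(4t)^{r(r+3)/2}|\partial F|$. By Theorem~\ref{main} and Lemma~\ref{faces}, there are pairwise disjoint faces $\sigma_1,\dots,\sigma_q$ of $F$ whose images have a common point.

We enlarge these faces to edges one at a time, keeping them disjoint. To enlarge $\sigma_i$, let $Z$ be the union of the other $q-1$ current sets, so $|Z|\le k$. Choose $e\in F$ containing $\sigma_i$ with $|e\cap Z|$ as small as possible. If $v\in e\cap Z$, then $v\notin\sigma_i$, and $e\setminus\{v\}$ lies in at least $k+1$ edges of $F$. So $v$ can be exchanged for a vertex outside $Z$, contrary to the choice of $e$. Hence $e$ avoids $Z$, as required. \qed

\section{Proof of Theorems \ref{selection} and \ref{halving}}

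Implicit constants in this section depend only on $d$. The first proof is a sampling argument in the style of Clarkson and Shor~\cite{CS}.

\medskip

{\bf Proof of Theorem \ref{selection}.} Let $D\ge1$ be the largest number of edges of $H$ with a common point. Note that $\beta\le1/2$. By Bertrand's postulate there is a prime $q$ with $d+\log(1/\beta)\le q=O(\log(1/\beta))$. Put
\[ s=q-d,\qquad C=(8q(d+1))^{(d+1)(d+4)/2},\qquad m=\frac{2C}{\beta},\qquad p=\frac mn. \]
Since $C^{d+1}=O((\log(1/\beta))^a)$, it is enough to show that $Dp^{d+1}=\Omega(1)$. This is clear if $p\ge1$, so assume $p<1$.

A {\em configuration} consists of $d$-sets $T_1,\dots,T_d\subset P$ and edges $e_1,\dots,e_s\in H$ with two properties. The hyperplanes spanned by the $T_j$ meet in a single point, which lies in every $e_i$. Also, the $e_i$ share no vertex with each other or with any $T_j$.

Any $q$ vertex-disjoint edges with a common point contain a configuration. To see this, take a vertex $x$ of the polytope in which they intersect. Then $x$ is the unique common point of $d$ of their facet hyperplanes. These hyperplanes come from at most $d$ of the edges, and at least $s$ other edges contain $x$.

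Let $Q$ be a $p$-random subset of $P$, and let $Y$ be the number of configurations with all their vertices in $Q$. For each $b\le d^2$, there are at most $2^{d^3}n^b$ choices of $T_1,\dots,T_d$ whose union has size $b$. Each choice belongs to at most $D^s$ configurations, and each of these has $b+s(d+1)$ vertices. As $np=m\ge1$,
\begin{equation}\label{config}
\bE Y\le d^22^{d^3}m^{d^2}(Dp^{d+1})^s.
\end{equation}
Remove from $H[Q]$ one edge of each such configuration. What remains has no $q$ vertex-disjoint edges with a common point. By Theorem~\ref{tverberg} with $r=d+1$, it has at most $C\binom{|Q|}d$ edges. Taking expectations,
\[ 2Cm^d=\beta m^{d+1}=\bE|H[Q]|\le Cm^d+\bE Y. \]
Therefore $\bE Y\ge1$, and \eqref{config} gives $Dp^{d+1}\ge(d^22^{d^3}m^{d^2})^{-1/s}$. Finally $\log m=O(\log q)+\log(1/\beta)=O(s)$, so $Dp^{d+1}=\Omega(1)$. \qed

\bigskip

{\bf Proof of Theorem \ref{halving}.} We use the reduction of B\'ar\'any, F\"uredi and Lov\'asz~\cite{BFL}. Let $H$ be the $d$-graph of the sets that span halving hyperplanes, viewed as $(d-1)$-simplices, and write $|H|=\beta n^d$. We may assume $H$ is nonempty, so $\log(1/\beta)=O(\log n)$. The following facts are in~\cite[Sections 11.3 and 9.1]{Mat1}.

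\medskip

(a) A line parallel to no halving hyperplane meets the relative interiors of $O(n^{d-1})$ edges of $H$. This is the Lov\'asz lemma.

(b) For $n$ points in general position in $\bR^{d-1}$, any point lies on the boundary of $O(n^{d-1})$ of the $(d-1)$-simplices they span.

\medskip

Project to $\bR^{d-1}$ along a direction parallel to no hyperplane spanned by $P$. The image of $P$ is in general position. By (a) and (b), every point of $\bR^{d-1}$ lies in $O(n^{d-1})$ projected edges. Theorem~\ref{selection} in dimension $d-1$ therefore gives
\[ \beta^dn^d=O\left(n^{d-1}(\log n)^{d^2(d+3)/2}\right). \]
Hence $\beta=O(n^{-1/d}(\log n)^{d(d+3)/2})$, which is the theorem. \qed

\section{Concluding remarks}

$\bullet$ We have shown that the ratio $|H|/|\partial H|$ needed to force a $K_t^r$-minor lies between $t-r$ and $(4t)^{r(r+3)/2}$. A positive answer to Question~\ref{linear} would nearly close this gap, and would also reduce the powers of the logarithms in Theorems~\ref{selection} and~\ref{halving}.

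\medskip

$\bullet$ The constant in Corollary~\ref{grunbaum} is far larger than the constant $k+2$ of Adiprasito~\cite{Adi}. Our argument does not decide whether $f_2\le4f_1$ for every complex with a continuous embedding in $\bR^4$. It would be interesting to know whether the random reservoirs in Lemma~\ref{basis} can be replaced by an algebraic choice that gives this bound.

\medskip

$\bullet$ We do not know whether the exponent $d+1$ in Theorem~\ref{selection} is best possible for any $d\ge2$. Corollary~\ref{deypach} has the right order of magnitude, so a smaller exponent would need more than a better bound in that corollary.

\end{document}
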